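\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=30truemm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\II{{\mathbb I}}
\def\sG{{\mathsf G}}
\def\bK{{\bf K}}
\def\cB{{\mathscr B}}
\def\cD{{\mathscr D}}
\def\cE{{\mathscr E}}
\def\cH{{\mathscr H}}
\def\cK{{\mathscr K}}
\def\cP{{\mathscr P}}
\def\fg{{\mathfrak g}}
\def\fp{{\mathfrak p}}
\def\dist{\operatorname{dist}}
\def\den{\operatorname{den}}
\def\Ad{\operatorname{Ad}}
\def\vol{\operatorname{vol}}
\def\dv{\operatorname{div}}

\title[Mass equidistribution for almost all Hecke eigenforms]{Mass equidistribution for almost all holomorphic Hecke eigenforms on Siegel and other Shimura varieties}
\author{Claude}
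\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 11F46, secondary 11F55, 11F60, 58J51}

\begin{document}

\begin{abstract}
We bound the variance of the $L^2$-mass of Siegel cusp forms of arbitrary degree over a Hecke eigenbasis, with a power saving in the weight. Consequently, the masses and the zero divisors of the eigenforms equidistribute once a proportion $O(k^{-\delta})$ of the forms of weight $k$ is discarded. The results are unconditional and extend to congruence quotients of the other bounded symmetric domains.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:Intro}

The holomorphic version of the quantum unique ergodicity conjecture predicts that the $L^2$-mass of a cuspidal Hecke eigenform spreads uniformly over the modular variety as the weight grows. For ${\bf SL}_2(\Z)$, Luo and Sarnak (\cite{LS}) proved this for almost all eigenforms by estimating a variance, and Holowinsky and Soundararajan (\cite{HS}) proved it for all of them. Marshall (\cite{Marshall}) and Nelson (\cite{Nelson}) extended the latter theorem to ${\bf GL}_2$ over number fields. By Shiffman--Zelditch (\cite{SZ}) and Rudnick (\cite{Rudnick}), equidistribution of the mass implies that of the zeros.

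Much less is known for Siegel cusp forms of degree $n\geq 2$. Cogdell and Luo (\cite{CL}) showed that the \emph{average} of the masses over an orthonormal basis equidistributes. J\"a\"asaari, Lester and Saha (\cite{JLS}) state the conjecture for individual eigenforms and prove it for Saito--Kurokawa lifts under the Generalized Riemann Hypothesis, together with its consequence for zero divisors. These lifts account for about $k$ of the roughly $k^3$ eigenforms of degree two and weight $k$. For a general eigenform the tools used in degree one are missing: there is no formula expressing the mass by $L$-values, and the Fourier coefficients are not Hecke eigenvalues.

In this paper we prove the conjecture for almost all eigenforms, in every degree. Set $d=n(n+1)/2$ and $X_n={\bf Sp}_n(\Z)\backslash{\mathfrak h}_n$. Let $\mu$ be the invariant probability measure on $X_n$. For a cusp form $F$ of weight $k$, let $\mu_F$ be the probability measure proportional to $|F(Z)|^2\det(\operatorname{Im}Z)^k\,d\mu(Z)$. For each $k$ with $nk$ even, fix an orthonormal Hecke eigenbasis $\cB_k$ of the cusp forms of weight $k$; then $\#\cB_k\asymp k^d$ for large $k$.

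\begin{thm}\label{Intro-T}
For every $n\geq 1$ there is $\delta>0$ with the following properties.
\begin{itemize}
\item[(i)] Uniformly in $k$ and in the Borel set $A\subset X_n$,
$$
\sum_{F\in\cB_k}|\mu_F(A)-\mu(A)|^2\ll_n k^{d-\delta}.
$$
\item[(ii)] There are subsets $\cE_k\subset\cB_k$ with $\#\cE_k\ll_n k^{d-\delta}$ such that, for any choice of $F_k\in\cB_k\setminus\cE_k$, we have the weak convergences
$$
\mu_{F_k}\longrightarrow\mu,\qquad
\tfrac1k[\dv F_k]\longrightarrow-\tfrac{i}{2\pi}\,\partial\bar\partial\log\det(\operatorname{Im}Z)\qquad(k\to\infty).
$$
\end{itemize}
\end{thm}

Theorems \ref{Main-T1} and \ref{Main-T2} give the general statements, with polynomial rates of convergence. They cover any fixed congruence level, as well as Hermitian, orthogonal, Hilbert--Siegel (of parallel weight) and exceptional modular forms, and compact Shimura varieties. To our knowledge, for $n\geq2$ equidistribution was not known for a positive proportion of the eigenforms. We do not prove that $\cE_k$ can be taken to be empty, which is the full conjecture.

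Our object of study is the spectral average
\begin{equation}\label{Intro-f0}
\sum_{F,F'\in\cB_k}\lambda_F(h)\,\lambda_{F'}(h)\,|\langle\Psi F,F'\rangle|^2,
\end{equation}
where $\Psi$ is a bounded function and $\lambda_F(h)$ is the eigenvalue of a Hecke operator $h$. We evaluate it when the degree of $h$ is at most a small power of $k$. The theorem then rests on three facts.
\begin{itemize}
\item The main term of \eqref{Intro-f0} is a matrix coefficient, in weight zero, of the Hecke operator given by the \emph{pointwise} square of $h$.
\item For $h=h_p*h_q$, with $h_p$ an $L^2$-normalized Hecke operator at $p$, this coefficient is small if $p\neq q$ and $\Psi$ has mean zero. It is bounded if $p=q$.
\item After summation over $p$ and $q$, the pair $(F,F')$ has the non-negative weight $(\sum_p\lambda_F(h_p)\lambda_{F'}(h_p))^2$, which is large for nearly all pairs with $F=F'$.
\end{itemize}

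Averaging an observable by Hecke operators is an idea found in the work of Kurlberg and Rudnick on the torus (\cite{KR}). The closest precedent for our argument is the quantum ergodicity theorem of Brooks, Le Masson and Lindenstrauss (\cite{BLL}), who estimate Hilbert--Schmidt norms on the sphere by propagating along the tree of one averaging operator. We use a single step at many primes, as in the amplification method of Iwaniec and Sarnak (\cite{IS}). This requires almost no harmonic analysis on buildings, so the rank of the group plays no role.

The paper is organized as follows. We fix notation in \S\ref{sec:Prel} and collect properties of the reproducing kernel in \S\ref{sec:Kernel}. The average \eqref{Intro-f0} is evaluated in \S\ref{sec:Average}, and the main theorems are proved in \S\ref{sec:Main}. Two lemmas used there are proved at the end: the local estimates for Hecke operators in \S\ref{sec:Local}, and a bound for the volume of the points almost fixed by a rational element in \S\ref{sec:Volume}.

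\section{Preliminaries}\label{sec:Prel}

\subsection{Groups and domains}\label{sec:Groups}
Let $\sG$ be a connected, simply connected, almost $\Q$-simple algebraic group. Thus $\sG={\rm Res}_{E/\Q}\sG'$ with $\sG'$ absolutely almost simple over a number field $E$. Let $\bK_\infty$ be a maximal compact subgroup of $G_\infty:=\sG(\R)$. We assume that $\cD:=G_\infty/\bK_\infty$ is a Hermitian symmetric domain of complex dimension $d\geq1$. We use its Harish-Chandra realization as a bounded domain in $\C^d$, with base point $o=0$.

Let $\fg={\mathfrak k}\oplus\fp$ be the Cartan decomposition of ${\rm Lie}(G_\infty)$, and $\dist$ the invariant distance on $\cD$ defined by the Killing form. For $x,y\in G_\infty$ we write $\dist(x,y):=\dist(xo,yo)$.

Fix a $\Q$-embedding $\sG\subset{\bf SL}_m$. For $g\in\sG(\Q)$, let $\den(g)$ be the least common denominator of the entries of $g$.

Let $L$ be a homogeneous holomorphic Hermitian line bundle on $\cD$, some positive power of which is a positive power of the canonical bundle. There is a character $\chi$ of $\bK_\infty$ such that the sections of $L^k$ are the functions $\varphi$ on $G_\infty$ with $\varphi(xu)=\chi(u)^k\varphi(x)$ for $u\in\bK_\infty$. The Chern form of $L$ is denoted by $c_1(L)$. In the Siegel case we take the bundle of forms of weight one, for which $c_1(L)=-\frac{i}{2\pi}\partial\bar\partial\log\det(\operatorname{Im}Z)$.

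\subsection{Congruence subgroups and Haar measures}
Let $\Gamma\subset\sG(\Q)$ be a congruence subgroup, and set
$$
Y:=\Gamma\backslash G_\infty,\qquad X:=\Gamma\backslash\cD.
$$
We normalize the Haar measure of $G_\infty$ by $\vol(Y)=1$, and write $\mu$ for the induced probability measure on $X$. Let $S_k=S_k(\Gamma)\subset L^2(Y)$ be the space of cuspidal holomorphic sections of $L^k$. A unit vector $\varphi\in S_k$ defines the probability measure $\mu_\varphi:=|\varphi|^2\mu$ on $X$.

Choose a multiple $N$ of $3$ such that $\Gamma$ contains
$$
\Gamma(N):=\{\gamma\in\sG(\Q)\cap{\bf SL}_m(\Z)\mid\gamma\equiv1_m\ ({\rm mod}\ N)\}.
$$
The group $\Gamma(N)$ is neat. Let $\bK_p$ be the group of elements of $\sG(\Q_p)\cap{\bf SL}_m(\Z_p)$ congruent to $1_m$ modulo $N\Z_p$. Note that $\bK_3$ is torsion free.

Let $S$ be any finite set of primes, containing the divisors of $N$, such that the closure of $\sG$ in ${\bf SL}_m$ is reductive over $\Z_p$ for $p\notin S$. Implied constants may depend on the data of \S\ref{sec:Groups} and on $\Gamma$, $N$, $S$.

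\emph{Except in Theorems \ref{Main-T1} and \ref{Main-T2}, we assume $\Gamma=\Gamma(N)$.}

\subsection{Hecke operators}\label{sec:Hecke}
Let $\cH$ be the restricted tensor product of the spherical Hecke algebras of $(\sG(\Q_p),\bK_p)$ for $p\notin S$, with $\vol(\bK_p)=1$. It is commutative; we write $*$ for its product and ${\bf e}$ for its unit. We view its elements as functions on $\sG(\A_{\rm f})$ that are bi-invariant under $\bK_{\rm f}:=\prod_p\bK_p$ and supported in $\bK_p$ at each $p\in S$.

Strong approximation identifies $\Gamma\backslash\sG(\Q)$ with $\bK_{\rm f}\backslash\sG(\A_{\rm f})$. Hence $\cH$ acts on functions on $Y$ by
$$
T(h)\varphi(x):=\sum_{g\in\Gamma\backslash\sG(\Q)}h(g)\,\varphi(gx).
$$
The norm of $T(h)$ on $L^2(Y)$ or $L^\infty(Y)$ is at most $\|h\|_1$. The space $S_k(\Gamma(N))$ has an orthonormal basis of joint eigenvectors of $\cH$. We call a joint eigenvector $\varphi$ a Hecke eigenform, and write $T(h)\varphi=\lambda_\varphi(h)\varphi$. For a general $\Gamma$ this notion is defined through the inclusion $S_k(\Gamma)\subset S_k(\Gamma(N))$. Classical Siegel eigenforms are Hecke eigenforms in this sense.

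Throughout, $h^2$ denotes the \emph{pointwise} square of $h$. For $M\geq1$, we say that $h\in\cH$ has \emph{size at most $M$} if it is real valued and
$$
h(g^{-1})=h(g),\qquad \|h\|_1\leq M,\qquad \den(g)\leq M\ \text{ for all $g\in\sG(\Q)$ with $h(g)\neq0$}.
$$
In this case $\lambda_\varphi(h)$ is real, $|\lambda_\varphi(h)|\leq M$, and $\|h^2\|_1=\|h\|_2^2\leq M^2$.

Let $\cP$ be the set of primes $p\notin S$ such that $\sG$ is split over $\Q_p$. It has positive density by Chebotarev's theorem. Let $L^2_0(Y)$ be the orthogonal complement of the constants. The following lemma is proved in \S\ref{sec:Local}.

\begin{lem}\label{HeckeLemma}
There are $A_0>0$ and, for each $p\in\cP$, an element $h_p$ of the Hecke algebra at $p$ such that
\begin{itemize}
\item[(i)] $h_p$ has size at most $p^{A_0}$, and $\|h_p\|_2=1$;
\item[(ii)] $\|h_p*h_p\|_2\ll1$;
\item[(iii)] the norm of $T(h_p^2)$ on $L^2_0(Y)$ is $O(p^{-1/2})$.
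\end{itemize}
\end{lem}

\subsection{Almost fixed points}
For $M\geq1$ and $0<\eta\leq1$, let $Y(M,\eta)$ be the set of $\Gamma y\in Y$ for which there is a non-central $\gamma\in\sG(\Q)$ with
$$
\den(\gamma)\leq M,\qquad\dist(\gamma y,y)<\eta.
$$
This is well defined, because conjugation by $\Gamma$ preserves denominators. The next lemma is proved in \S\ref{sec:Volume}.

\begin{lem}\label{VolumeLemma}
There are $A_1,a_1>0$ such that $\vol(Y(M,\eta))\ll M^{A_1}\eta^{a_1}$.
\end{lem}

\section{Cusp forms and the reproducing kernel}\label{sec:Kernel}

\subsection{The kernel function}
We recall some standard facts on holomorphic discrete series of scalar type (\cite{HC}, \cite{Godement}, \cite{BB}). The canonical automorphy factor of the bounded realization provides a nowhere vanishing holomorphic section $\phi$ of $L$ with $\phi(1)=1$ and $\phi(x^{-1})=\overline{\phi(x)}$. In the Siegel case it corresponds to the function $\det((Z+i1_n)/2i)^{-1}$.

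Write $|\phi|^2=e^{-\kappa}$. Then $\kappa$ is a smooth $\bK_\infty$-invariant function on $\cD$, and $c_1(L)=\frac{i}{2\pi}\partial\bar\partial\kappa$. In the usual Cartan coordinates $(t_j)$, the function $\kappa$ is a linear combination of the $\log\cosh t_j$ with positive coefficients. Hence there is $c>0$ such that
\begin{equation}\label{Decay}
|\phi(y^{-1}x)|\leq\exp\bigl(-c\,\ell(\dist(x,y))\bigr),\qquad\ell(t):=\min(t^2,t).
\end{equation}
In particular $\phi^k$ is integrable for $k\geq k_0$. We always assume $k\geq k_0$, and enlarge the constant $k_0$ when needed.

Set $c_k:=\|\phi^k\|_{L^2(G_\infty)}^{-2}$ and $\Phi_k:=c_k\phi^k$. Right convolution by $\Phi_k$ is the orthogonal projection of $L^2(Y)$ onto $S_k$. Thus, for any orthonormal basis $\cB$ of $S_k$, we have Godement's formula
\begin{equation}\label{Godement}
\cK(x,y):=\sum_{\varphi\in\cB}\varphi(x)\overline{\varphi(y)}=\sum_{\gamma\in\Gamma}\Phi_k(y^{-1}\gamma x).
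\end{equation}

Near $o$, the function $\kappa$ is a positive definite Hermitian form plus $O(|z|^4)$. By \eqref{Decay} and Laplace's method, $\int_\cD e^{-k\kappa}\,c_1(L)^d/d!=k^{-d}(1+O(k^{-1}))$. With our normalization of the measure, this reads
\begin{equation}\label{FormalDegree}
c_k=\frac{k^d}{d!}\int_Xc_1(L)^d+O(k^{d-1}).
\end{equation}

\begin{lem}\label{Separated}
Let $(y_i)$ be a family in $G_\infty$ with $\dist(y_i,y_j)\geq k^{-1/4}$ for $i\neq j$. Then, uniformly in the family, in $i$ and in $k$,
$$
\sum_{j\neq i}\Bigl(|\Phi_k(y_j^{-1}y_i)|+\int_{G_\infty}|\Phi_k(y_i^{-1}x)\Phi_k(y_j^{-1}x)|\,dx\Bigr)\ll1.
$$
\end{lem}

\begin{proof}
Set $t_j=\dist(y_i,y_j)$. Every $x$ is at distance at least $t_j/2$ from $y_i$ or from $y_j$. Moreover $\|\phi^k\|_1\leq\|\phi^{k_0}\|_1$. By \eqref{Decay} and \eqref{FormalDegree}, the $j$-th term is therefore $O(k^{2d}e^{-ck\ell(t_j)/4})$.

The balls of radius $k^{-1/4}/2$ around the points $y_jo$ are disjoint. So the number of $j$ with $t_j\leq t$ is $O(k^{d/2}e^{Ct})$ for a constant $C$. The sum is thus
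$$
\ll k^{5d/2}\Bigl(e^{-c\sqrt k/4}+\sum_{t=1}^\infty e^{Ct-ckt/4}\Bigr)\ll1.\qedhere
$$
\end{proof}

\subsection{The dimension}

\begin{lem}\label{Dimension}
We have $\dim S_k\leq c_k+O(k^{d-1})$.
\end{lem}

\begin{proof}
Choose $e\geq1$ such that $L^e$ is a power of the canonical bundle, with exponent at least $2$. Since $\Gamma$ is neat, the Hirzebruch--Mumford proportionality theorem (\cite[Corollary 3.5]{Mumford}) gives
$$
\dim S_k=\frac{k^d}{d!}\int_Xc_1(L)^d+O(k^{d-1})\qquad\text{if $e\mid k$}.
$$
The group $\Gamma$ acts freely and discontinuously on $\cD$. So \eqref{Godement} and Lemma \ref{Separated} show that the kernel of weight $j$ takes the value $c_j+O(1)$ at $(1,1)$ when $j$ is large. Hence $S_j\neq0$ for all $j\geq j_0$, say.

Given $k$, choose $j_0\leq j<j_0+e$ with $e\mid k+j$. Multiplication by a non-zero element of $S_j$ embeds $S_k$ in $S_{k+j}$. The lemma now follows from \eqref{FormalDegree}.
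\end{proof}

\section{The spectral average}\label{sec:Average}

Let $\cB$ be an orthonormal basis of $S_k$ consisting of Hecke eigenforms. For $h\in\cH$ and a bounded measurable function $\Psi$ on $X$, define
$$
\II(h,\Psi):=\sum_{\varphi,\varphi'\in\cB}\lambda_\varphi(h)\,\lambda_{\varphi'}(h)\,|\langle\Psi\varphi,\varphi'\rangle|^2.
$$
We also need the smoothed function
$$
\Psi_k(y):=c_k^{-1}\int_{G_\infty}\Psi(yx)\,|\Phi_k(x)|^2\,dx.
$$
Since $c_k^{-1}|\Phi_k|^2dx$ is a probability measure, $\Psi_k$ has the same mean as $\Psi$, and $\|\Psi_k\|_\infty\leq\|\Psi\|_\infty$.

\begin{prop}\label{BasicFormula}
There are $A,a>0$ such that, for every $h$ of size at most $M$,
$$
\II(h,\Psi)=c_k\,\langle T(h^2)\Psi_k,\Psi\rangle+O\bigl(M^Ak^{d-a}\|\Psi\|_\infty^2\bigr).
$$
\end{prop}

\begin{proof}
We may assume $\|\Psi\|_\infty\leq1$. Applying $T(h)$ to \eqref{Godement} in the variable $y$ gives
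\begin{equation}\label{HeckeKernel}
\cK_h(x,y):=\sum_{\varphi\in\cB}\lambda_\varphi(h)\varphi(x)\overline{\varphi(y)}=\sum_{g\in\sG(\Q)}h(g)\,\Phi_k((gy)^{-1}x).
\end{equation}
Expanding the first expression, we find
\begin{equation}\label{AverageIntegral}
\II(h,\Psi)=\int_Y\overline{\Psi(y)}\,I(y)\,dy,\qquad I(y):=\int_Y\Psi(x)\,|\cK_h(x,y)|^2\,dx.
\end{equation}
Set $Y':=Y(M^2,k^{-1/4})$ and $v:=\vol(Y')$. Lemma \ref{VolumeLemma} gives $v\ll M^{2A_1}k^{-a_1/4}$.

Suppose first that $y\notin Y'$. Let $g\neq g'$ be elements of $\sG(\Q)$ in the support of $h$. Then $\gamma=g^{-1}g'$ has denominator at most $M^2$. It is a non-trivial element of the torsion-free group $\bK_3$, so it does not lie in the finite center of $\sG$. Consequently $\dist(gy,g'y)\geq k^{-1/4}$. By the second expression in \eqref{HeckeKernel} and unfolding,
$$
I(y)=\sum_{g\in\Gamma\backslash\sG(\Q)}\ \sum_{g'\in\sG(\Q)}h(g)h(g')\int_{G_\infty}\Psi(x)\,\Phi_k((gy)^{-1}x)\,\overline{\Phi_k((g'y)^{-1}x)}\,dx.
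$$
By Lemma \ref{Separated}, this converges absolutely, and the terms with $g'\neq g$ contribute $O(\|h\|_1\|h\|_\infty)=O(M^2)$. For $g'=g$ the integral equals $c_k\Psi_k(gy)$. Therefore
\begin{equation}\label{GoodPoints}
I(y)=c_k\,T(h^2)\Psi_k(y)+O(M^2)\qquad(y\notin Y').
\end{equation}

The set $Y'$ contains the neighborhoods of the cusps, and there we use the dimension bound. For $y\notin Y'$, Lemma \ref{Separated} applies to the family $(\gamma y)_{\gamma\in\Gamma}$ and gives $\cK(y,y)=c_k+O(1)$. Hence, by Lemma \ref{Dimension},
$$
\int_{Y'}\cK(y,y)\,dy=\dim S_k-c_k(1-v)+O(1)\ll k^dv+k^{d-1}.
$$
By orthonormality, $|I(y)|\leq\sum_\varphi\lambda_\varphi(h)^2|\varphi(y)|^2\leq M^2\cK(y,y)$ for every $y$. So $Y'$ contributes $O(M^2(k^dv+k^{d-1}))$ to \eqref{AverageIntegral}.

Finally, we insert \eqref{GoodPoints} into \eqref{AverageIntegral} and extend the integral of its main term to all of $Y$. This introduces an error $O(M^2k^dv)$. The proposition follows with $A=2A_1+2$ and $a=\min(1,a_1/4)$.
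\end{proof}

The case $\Psi=1$ is the formula
\begin{equation}\label{Trace}
\sum_{\varphi\in\cB}\lambda_\varphi(h)^2=c_k\|h\|_2^2+O(M^Ak^{d-a}).
\end{equation}

\section{Equidistribution of mass and zeros}\label{sec:Main}

\subsection{The variance}

\begin{thm}\label{Main-T1}
Let $\sG$ and $L$ be as in \S\ref{sec:Groups}, and let $\Gamma$ be any congruence subgroup. There is $\delta>0$ such that, for every $k\geq1$, every orthonormal set $\cB$ of Hecke eigenforms in $S_k(\Gamma)$, and every bounded measurable function $\Psi$ on $X$,
$$
\sum_{\varphi\in\cB}|\mu_\varphi(\Psi)-\mu(\Psi)|^2\ll k^{d-\delta}\,\|\Psi\|_\infty^2.
$$
\end{thm}

\begin{proof}
The inclusion $S_k(\Gamma)\subset S_k(\Gamma(N))$ is isometric, and $\cB$ extends to an orthonormal Hecke eigenbasis of the larger space. So we may assume that $\Gamma=\Gamma(N)$ and that $\cB$ is a basis. We may also assume that $k$ is large, $\mu(\Psi)=0$ and $\|\Psi\|_\infty\leq1$.

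Let $P$ be a large parameter. Below, $p$ and $q$ run over $\cP\cap[P,2P]$. The number $J$ of these primes satisfies $P^{1/2}\ll J\leq P$. By Lemma \ref{HeckeLemma}(i), each of ${\bf e}$, $h_p$ and $h_p*h_q$ has size at most $(2P)^{2A_0}$. We choose
$$
P=k^{a/(2A_0A+1)}.
$$
For these operators, the error terms in Proposition \ref{BasicFormula} and in \eqref{Trace} are then $O(k^d/P)$. Set
$$
W_\varphi:=\sum_p\lambda_\varphi(h_p)^2.
$$

We first bound the variance weighted by $W_\varphi^2$. Since the eigenvalues are real,
\begin{align*}
\sum_{\varphi}W_\varphi^2\,|\mu_\varphi(\Psi)|^2
&\leq\sum_{\varphi,\varphi'}\Bigl(\sum_p\lambda_\varphi(h_p)\lambda_{\varphi'}(h_p)\Bigr)^2|\langle\Psi\varphi,\varphi'\rangle|^2\\
&=\sum_{p,q}\II(h_p*h_q,\Psi).
\end{align*}
If $p\neq q$, then $(h_p*h_q)^2=h_p^2*h_q^2$, because the two factors live at different places. As $\Psi_k\in L^2_0(Y)$, Proposition \ref{BasicFormula} and Lemma \ref{HeckeLemma}(iii) give $\II(h_p*h_q,\Psi)\ll k^d/P$.

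If $p=q$, the norm of $T((h_p*h_p)^2)$ is at most $\|h_p*h_p\|_2^2$. By Lemma \ref{HeckeLemma}(ii) we get $\II(h_p*h_p,\Psi)\ll k^d$. Altogether,
\begin{equation}\label{Weighted}
\sum_\varphi W_\varphi^2\,|\mu_\varphi(\Psi)|^2\ll k^d\,(J^2/P+J)\ll k^dJ.
\end{equation}

Next we show that $W_\varphi$ is rarely small. The elements ${\bf e}$, $h_p$, and $h_p*h_q$ with $p\neq q$ all have $L^2$-norm $1$. Hence \eqref{Trace} yields
\begin{align*}
\sum_\varphi(W_\varphi-J)^2
&=\sum_{p,q}\sum_\varphi\lambda_\varphi(h_p*h_q)^2-2J\sum_p\sum_\varphi\lambda_\varphi(h_p)^2+J^2\sum_\varphi\lambda_\varphi({\bf e})^2\\
&=c_k\sum_p\bigl(\|h_p*h_p\|_2^2-1\bigr)+O(J^2k^d/P)\ll k^dJ.
\end{align*}
So $W_\varphi<J/2$ for only $O(k^d/J)$ forms $\varphi$. For these we use $|\mu_\varphi(\Psi)|\leq1$, and for the others we use \eqref{Weighted}. We obtain
$$
\sum_\varphi|\mu_\varphi(\Psi)|^2\ll k^d/J,
$$
which proves the theorem with $\delta=a/(4A_0A+2)$.
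\end{proof}

The Hecke condition cannot be dropped, in contrast with the result of \cite{CL}, which holds for any basis. Indeed, let $\Gamma=\Gamma(N)$, and let $\Psi\neq0$ be real, bounded, continuous and of mean zero. Take an orthonormal basis that diagonalizes the Hermitian form $\langle\Psi\varphi,\varphi'\rangle$. The sum in the theorem then equals $\II({\bf e},\Psi)$, since this quantity is independent of the basis. By Proposition \ref{BasicFormula} it is asymptotic to $c_k\|\Psi\|_2^2$.

\subsection{Individual forms and their divisors}
We lift $\mu$ to an invariant measure on $\cD$, and regard $|\varphi|^2$ as a function on $\cD$. Let $[\dv\varphi]$ be the current of integration over the zero divisor of $\varphi$ in $\cD$, counted with multiplicity.

\begin{thm}\label{Main-T2}
In the setting of Theorem \ref{Main-T1}, put $\delta':=\delta/(6d+5)$. Let $\cB_k$ be an orthonormal set of Hecke eigenforms in $S_k(\Gamma)$. There are subsets $\cE_k\subset\cB_k$ with $\#\cE_k\ll k^{d-\delta'}$ such that the following holds for every compact $\Omega\subset\cD$, every $k$ sufficiently large in terms of $\Omega$, and every $\varphi\in\cB_k\setminus\cE_k$.
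\begin{itemize}
\item[(i)] For every $C^1$-function $\psi$ supported in $\Omega$,
$$
\int_\cD\psi\,|\varphi|^2\,d\mu=\int_\cD\psi\,d\mu+O_\Omega\bigl(k^{-\delta'}\|\psi\|_{C^1}\bigr).
$$
\item[(ii)] For every smooth $(d-1,d-1)$-form $\alpha$ supported in $\Omega$,
$$
\frac1k\int_{\dv\varphi}\alpha=\int_\cD c_1(L)\wedge\alpha+O_\Omega\bigl(k^{-2\delta'}\|\alpha\|_{C^2}\bigr).
$$
\end{itemize}
In particular, $\mu_{\varphi_k}\to\mu$ and $k^{-1}[\dv\varphi_k]\to c_1(L)$ weakly for any $\varphi_k\in\cB_k\setminus\cE_k$.
\end{thm}

\begin{proof}
Set $r:=k^{-\delta'}$, and tile $\C^d$ by half-open cubes of side $r$. Let $\bar\Gamma$ be the image of $\Gamma$ in ${\rm Aut}(\cD)$. For a cube $Q\subset\cD$, define a function on $X$ by
$$
\Psi_Q(z):=\#\{\gamma\in\bar\Gamma\mid\gamma z\in Q\}.
$$
We call $Q$ admissible if $Q\subset\cD$ and $\|\Psi_Q\|_\infty\leq r^{-1}$. Since $\cD$ is bounded, there are $O(r^{-2d})$ admissible cubes. Since $\bar\Gamma$ acts properly, every cube meeting $\Omega$ is admissible when $k$ is large.

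Let $\cE_k$ consist of those $\varphi\in\cB_k$ for which the inequality
\begin{equation}\label{Cubes}
\Bigl|\int_Q(|\varphi|^2-1)\,d\mu\Bigr|\leq r^{2d+1}
\end{equation}
fails for some admissible $Q$. The integral equals $\mu_\varphi(\Psi_Q)-\mu(\Psi_Q)$. So Theorem \ref{Main-T1} gives
$$
\#\cE_k\ll r^{-2d}\cdot r^{-4d-2}\cdot k^{d-\delta}r^{-2}=k^{d-\delta'}.
$$

Let $\varphi\notin\cE_k$. The cubes meeting $\Omega$ satisfy $\mu(Q)\asymp_\Omega r^{2d}$. On each of them $\psi$ is constant up to $O(r\|\psi\|_{C^1})$. Summing \eqref{Cubes} over these cubes proves (i).

For (ii) we use subharmonicity, following \cite{SZ}, \cite{Rudnick} and the quantitative treatment in \cite{LMR}. Write $\varphi=f\phi^k$ with $f$ holomorphic on $\cD$, and set
$$
u:=k^{-1}\log|\varphi|^2=k^{-1}\log|f|^2-\kappa.
$$
By \eqref{Godement} for $\Gamma(N)$, we have $|\varphi|^2\ll_\Omega k^d$ on a neighborhood of $\Omega$. Thus $u^+:=\max(u,0)\ll_\Omega k^{-1}\log k$ there. This is $O_\Omega(r^2)$, since $2\delta'<1$.

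By \eqref{Cubes}, each cube $Q$ meeting $\Omega$ contains a point $z_Q$ with $|\varphi(z_Q)|^2\geq1/2$. Let $B_Q\supset Q$ be the closed Euclidean ball with center $z_Q$ and radius $\sqrt{2d}\,r$. The function $u+\kappa$ is subharmonic, and the Lebesgue mean of $\kappa$ over $B_Q$ is $\kappa(z_Q)+O_\Omega(r^2)$. So the mean of $u$ over $B_Q$ is at least $-k^{-1}\log2-O_\Omega(r^2)$.

As $|u|=2u^+-u$, the mean of $|u|$ over $B_Q$ is $O_\Omega(r^2)$. Summing over $Q$ gives $\|u\|_{L^1(\Omega)}\ll_\Omega r^2$. Now (ii) follows from the Poincar\'e--Lelong formula
$$
k^{-1}[\dv\varphi]-c_1(L)=\tfrac{i}{2\pi}\,\partial\bar\partial u.
$$

Every compactly supported continuous function on $X$ is the $\bar\Gamma$-sum of one on $\cD$. So (i) gives $\mu_{\varphi_k}\to\mu$ against such functions. Since all these measures have total mass $1$, the convergence holds against all bounded continuous functions.
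\end{proof}

Theorem \ref{Intro-T} is the case $\Gamma={\bf Sp}_n(\Z)$ of Theorems \ref{Main-T1} and \ref{Main-T2}, with $\delta'$ in place of $\delta$.

\section{Hecke operators at split primes}\label{sec:Local}

We prove Lemma \ref{HeckeLemma}. Let $p\in\cP$. Then $\sG(\Q_p)=\prod_{w\mid p}\sG'(E_w)$, where $E_w=\Q_p$ and each factor is split. Fix one place $w$, a split maximal torus of the reductive $\Z_p$-model of that factor, and a positive system of roots. Let $\beta$ be the highest root, $\nu$ its coroot, and $\rho$ half the sum of the positive roots. Define
$$
C_p:=\bK_p\,\nu(p)\,\bK_p,\qquad D_p:=\vol(C_p),\qquad h_p:=D_p^{-1/2}\,{\bf 1}_{C_p}.
$$
We have $D_p\asymp p^{2\langle\rho,\nu\rangle}$ uniformly in $p$ (\cite{Macdonald}).

\begin{proof}[Proof of Lemma \ref{HeckeLemma}]
(i) Clearly $\|h_p\|_2=1$ and $\|h_p\|_1=D_p^{1/2}$. Since $-\nu$ is conjugate to $\nu$ under the Weyl group, $C_p^{-1}=C_p$. In a suitable basis of $\Z_p^m$, the matrix $\nu(p)$ is diagonal, and its entries are powers of $p$ with bounded exponents. So the denominators in $C_p$ are at most a fixed power of $p$.

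(ii) By Macdonald's formula (\cite{Macdonald}), the Satake transform of ${\bf 1}_{C_p}$ is
$$
p^{\langle\rho,\nu\rangle}P_\nu(z;p^{-1}).
$$
Here the Hall--Littlewood polynomial $P_\nu(z;t)$ is a Laurent polynomial on the dual torus, with coefficients in $\Z[t]$ that depend only on the root datum. Hence the Satake transform of $h_p$ is bounded on the compact dual torus, uniformly in $p$. The spherical Plancherel measure is supported on this torus, so $\|h_p*h_p\|_2\ll\|h_p\|_2=1$.

(iii) We identify $L^2_0(Y)$ with the space of $\bK_{\rm f}$-fixed vectors in the representation $\pi$ of $\sG(\A)$ on the functions of mean zero in $L^2(\sG(\Q)\backslash\sG(\A))$. Since $h_p^2=D_p^{-1}{\bf 1}_{C_p}$, we have
$$
\langle T(h_p^2)\xi,\xi'\rangle=\langle\pi(\nu(p))\xi,\xi'\rangle,\qquad\xi,\xi'\in L^2_0(Y).
$$
By strong approximation for $\sG'$ with respect to $w$, the group $\sG'(E_w)$ has no non-zero invariant vector in $\pi$.

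Suppose that $\sG'$ has absolute rank at least two. We apply Oh's bound (\cite[Theorem 1.1]{Oh}) to the strongly orthogonal system $\{\beta\}$. For spherical unit vectors in a unitary representation without invariant vectors, it bounds this coefficient by the Harish-Chandra function of ${\bf PGL}_2(\Q_p)$ at ${\rm diag}(\beta(\nu(p)),1)={\rm diag}(p^2,1)$. That value is at most $3p^{-1}$.

Suppose that $\sG'$ has absolute rank one, so that it is an inner form of ${\bf SL}_2$ over $E$. By the Jacquet--Langlands correspondence and the theorem of Gelbart and Jacquet (\cite{JL}, \cite{GJ}), the spherical representations of ${\bf SL}_2(E_w)$ occurring in $\pi$ come from unitary representations of ${\bf GL}_2(E_w)$ with Satake parameters of absolute value at most $p^{1/4}$. Their spherical functions at $\nu(p)$ are $O(p^{-1}\cdot p^{2/4})=O(p^{-1/2})$.
\end{proof}

Part (iii) is a case of the equidistribution of Hecke points, and the argument above is the one of \cite{COU}.

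\section{The volume of the set of almost fixed points}\label{sec:Volume}

In this section $C$ denotes a positive constant that depends only on $\sG\subset{\bf SL}_m$ and may change from line to line. For $R\geq2$, let $B_R\subset\cD$ be the ball of radius $\log R$ around $o$. If $\dist(x,1)\ll\log R$, then the Cartan decomposition shows that the entries of $x^{\pm1}$ and of $\Ad(x)^{\pm1}$ are $O(R^C)$.

Set $\fg_0:=\fp+[\fp,\fp]$. This is the sum of the non-compact simple ideals of $\fg$.

\begin{lem}\label{Liouville}
Let $\gamma\in\sG(\Q)$ be non-central, with $\den(\gamma)\leq R$ and $\dist(\gamma,1)\leq2\log R+1$. Then $\|(\Ad(\gamma)-1)|_{\fg_0}\|\gg R^{-C}$.
\end{lem}

\begin{proof}
View $\Ad(\gamma)-1$ as a matrix over $E$, in a fixed basis of ${\rm Lie}(\sG')$. Since $\gamma$ is not central, this matrix has a non-zero entry $b$. The denominator of $b$ and all its archimedean conjugates are $O(R^C)$. Hence $|{\rm N}_{E/\Q}(b)|\gg R^{-C}$, and so every conjugate of $b$ is $\gg R^{-C}$ in absolute value. We apply this at a place where $\sG'$ is non-compact.
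\end{proof}

\begin{lem}\label{OneElement}
Let $\gamma$ be as in Lemma \ref{Liouville}, and let $0<\eta\leq1$. The set
$$
U_\gamma:=\{z\in B_R\mid\dist(\gamma z,z)<\eta\}
$$
has invariant measure $O(R^C\eta)$.
\end{lem}

\begin{proof}
We may assume that $U_\gamma$ contains a point $y_0o$. Write
$$
y_0^{-1}\gamma y_0=u\exp(V),\qquad u\in\bK_\infty,\quad V\in\fp.
$$
Then $|V|<\eta$. Let $\epsilon$ be the norm of $\Ad(u)-1$ on $\fp$. Since $\Ad(u)$ preserves brackets, the norm of $\Ad(u)-1$ on $\fg_0$ is $O(\epsilon)$. Hence
$$
\|(\Ad(\gamma)-1)|_{\fg_0}\|\ll R^C(\epsilon+\eta),
$$
and Lemma \ref{Liouville} gives $\epsilon+\eta\gg R^{-C}$. If $\eta\geq\epsilon$, the assertion follows because $B_R$ has measure $O(R^C)$. So we may assume $\epsilon\gg R^{-C}$.

Write a point of $U_\gamma$ as $y_0\exp(W)o$, with $W\in\fp$ and $|W|\leq2\log R$. The element $\exp(V)$ moves $\exp(W)o$ by a distance
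$$
\ll\|\Ad(\exp(-W))V\|\ll R^C\eta,
$$
while $u\exp(V)$ moves it by less than $\eta$. Therefore $u$ moves it by $O(R^C\eta)$. Since $\cD$ has non-positive curvature, its exponential map does not decrease distances. Thus
$$
|\Ad(u)W-W|\leq\dist\bigl(u\exp(W)o,\,\exp(W)o\bigr)\ll R^C\eta.
$$
This confines $W$ to a slab of width $O(R^C\eta/\epsilon)=O(R^C\eta)$ inside the ball $|W|\leq2\log R$. On that ball the Jacobian of the exponential map is $O(R^C)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{VolumeLemma}]
By reduction theory (\cite{Borel}), $Y$ is covered by finitely many translates of a Siegel set, on which the Haar measure decays exponentially along the split torus. So there is $b>0$ such that the complement in $X$ of the image of $B_R$ has measure $O(R^{-b})$.

Let $R\geq2M$. The image in $X$ of $Y(M,\eta)$ is covered by this complement and by the images of the sets $U_\gamma$, with $\gamma$ non-central and $\den(\gamma)\leq M$. If $U_\gamma$ is non-empty, then $\dist(\gamma,1)\leq2\log R+1$. Thus the entries of $\gamma$ are $O(R^C)$, and there are only $O(R^C)$ such elements $\gamma$. By Lemma \ref{OneElement},
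$$
\vol(Y(M,\eta))\ll R^{-b}+R^C\eta.
$$
We fix this last value of $C$ and take $R=2M\eta^{-1/(2C)}$. This proves the lemma with $A_1=C$ and $a_1=\min(1/2,\,b/(2C))$.
\end{proof}

\end{document}
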